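\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator*{\osc}{osc}

\title{Gradient regularity of the fractional $p$-Laplacian for all $s$ and $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that fractional $p$-harmonic functions are locally $C^{1,\alpha}$ for every $p\in(1,\infty)$ and $s\in(0,1)$. The same holds for solutions of $(-\Delta_p)^su=f$ when $f$ has $\beta>\min\{1,p-1-sp\}$ derivatives in the H\"older sense, and this threshold is sharp. For $sp\le p-2$, where even Lipschitz continuity was open, fractional $p$-harmonic functions are of class $C^{p-1}$. This is optimal unless $p$ is an even integer, in which case they are smooth. For bounded $f$ we obtain the optimal exponent of the gradient when $sp$ is slightly larger than $p-1$.
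\end{abstract}

\maketitle

\section{Introduction}

This article concerns the interior regularity of weak solutions to
\begin{equation}\label{eq}
(-\Delta_p)^su=f\quad\text{in }\Omega\subset\R^n,
\end{equation}
where $n\ge1$, $p>1$, $s\in(0,1)$ and
\[
(-\Delta_p)^su(x)={\rm PV}\int_{\R^n}|u(x)-u(y)|^{p-2}(u(x)-u(y))\frac{dy}{|x-y|^{n+sp}}.
\]
For $\beta=k+\theta$, with an integer $k\ge0$ and $\theta\in(0,1]$, we write $\cC^\beta=C^{k,\theta}$. Thus $\cC^1$ is the Lipschitz class. We also set $\cC^0=L^\infty$, $p'=\frac p{p-1}$, and
\[
\cN(u)=\|u\|_{L^\infty(B_2)}+\Big(\int_{|y|\ge2}\frac{|u(y)|^{p-1}}{|y|^{n+sp}}\,dy\Big)^{\frac1{p-1}}.
\]

Biswas and Topp \cite{BT} proved that $u\in\cC^{\min\{1,sp'\}}_\loc$ if $f$ is bounded and $sp'\ne1$. In particular, solutions are Lipschitz when $sp>p-1$. Our main result upgrades Lipschitz continuity to H\"older continuity of the gradient, and it removes every restriction on $s$ and $p$ once $f$ is regular enough.

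\begin{thm}\label{T1}
Let $p\in(1,\infty)$, $s\in(0,1)$, and let $\beta\ge0$ satisfy
\begin{equation}\label{thr}
\beta>\min\{1,\,p-1-sp\}.
\end{equation}
There is $\alpha=\alpha(n,s,p,\beta)>0$ such that every weak solution of \eqref{eq} with $f\in\cC^\beta_\loc(\Omega)$ belongs to $C^{1,\alpha}_\loc(\Omega)$. If $f=0$ and $\Omega=B_2$, then $\|u\|_{C^{1,\alpha}(B_1)}\le C\cN(u)$ with $C=C(n,s,p,\beta)$.
\end{thm}

The statement fails if equality holds in \eqref{thr}; see Section~\ref{S5}. Theorem~\ref{T1} is an immediate consequence of Theorems~\ref{T2} and~\ref{T3} below, which are more precise.

\begin{thm}\label{T2}
Let $p>1$ and let $I$ be a compact subset of $\{s\in(0,1):sp>p-2\}$. There is $\alpha_0=\alpha_0(n,p,I)\in(0,1)$ with the following property. Let $s\in I$, $\beta\in[0,1]$ and $\gamma:=sp+\beta-(p-1)>0$. If $u$ is a weak solution of \eqref{eq} in $B_2$, then
\[
\|u\|_{C^{1,\alpha}(B_1)}\le C\Big(\cN(u)+\|f\|_{\cC^\beta(B_2)}^{\frac1{p-1}}\Big),\qquad
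\alpha=\min\Big\{\alpha_0,\frac{\gamma}{\max\{1,p-1\}}\Big\},
\]
where $C$ depends only on $n,p,I,s,\beta$.
\end{thm}

Taking $\beta=0$, and for $I$ a neighbourhood of $\frac{p-1}p$, we continue the sharp exponent of \cite{BT} beyond $1$.

\begin{cor}\label{cor}
There is $\eps=\eps(n,p)>0$ such that, if $p-1<sp\le p-1+\eps$ and $f\in L^\infty_\loc(\Omega)$, then $u\in\cC^{sp'}_\loc(\Omega)$ for $p\ge2$, and $u\in\cC^{sp-p+2}_\loc(\Omega)$ for $p<2$. Neither exponent can be increased.
\end{cor}

In the remaining range we determine the regularity of fractional $p$-harmonic functions exactly.

\begin{thm}\label{T3}
Let $sp\le p-2$. Let $0<\beta\le p-1$, or let $\beta>0$ be arbitrary if $p$ is an even integer.
\begin{itemize}
\item[(i)] If $f\in\cC^\beta_\loc(\Omega)$, then every weak solution of \eqref{eq} belongs to $\cC^\beta_\loc(\Omega)$.
\item[(ii)] If $f=0$ and $\Omega=B_2$, then $\|u\|_{\cC^\beta(B_1)}\le C(n,s,p,\beta)\,\cN(u)$.
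\item[(iii)] If $p$ is not an even integer, there is a bounded solution of $(-\Delta_p)^su=0$ in $B_1$ that belongs to $\cC^\lambda_\loc(B_1)$ for no $\lambda>p-1$.
\end{itemize}
\end{thm}

\subsection{Earlier work and new ingredients}
H\"older continuity with a small exponent goes back to Di Castro, Kuusi and Palatucci \cite{DKP}. Explicit exponents were obtained in \cite{BLS,GL,BDLMS}, and the endpoint for bounded $f$ in \cite{BT}. The sharp modulus for $sp=p-1$ is due to Xiao \cite{X}. For H\"older continuous $f$, Biswas and Sen \cite{BS} proved Lipschitz continuity when $sp+\beta>p-1$ and $\beta\le1$. For $sp\le p-2$, the results of \cite{BDLMS,BS} stop at exponents below $\frac{sp}{p-2}$, even if $f=0$.

Giovagnoli, Jesus and Silvestre \cite{GJS} proved the $C^{1,\alpha}$ estimate for $f=0$, $p\ge2$ and $sp>p-2$. They remark that solutions are not expected to be Lipschitz for $sp<p-2$. Theorem~\ref{T3} shows that, on the contrary, they are. Zhang \cite{Z} proved the $C^{1,\alpha}$ estimate for $f=0$, $p<2$, $sp>p-1$, $n\ge2$ and globally bounded solutions. Giovagnoli and Jesus \cite{GJ} added a right-hand side to \cite{GJS}. For $p\ge2$ they proved Theorem~\ref{T2} with an exponent that is always strictly below $\frac{\gamma}{p-1}$, and they conjectured that $u\in\cC^{sp'}_\loc$ for bounded $f$ and $sp'\neq1$.

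To our knowledge, the following are therefore new: the range $sp\le p-2$; the range $p<2$, $sp\le p-1$; gradient H\"older estimates with a right-hand side for $p<2$; and the sharp exponents of Corollary~\ref{cor}. The corollary proves the conjecture of \cite{GJ} for $p\ge2$ and $sp'$ close to $1$, and shows that its exponent must be changed for $p<2$. We do not settle that conjecture for all $s$. Our $\alpha_0$ comes from compactness and is not explicit.

The proof of Theorem~\ref{T2} treats all $p>1$ at once and uses none of the known gradient H\"older estimates, but it borrows two ideas from them. Applying the Ishii--Lions method \cite{IL,BCI,BT} to $u$ minus a linear function is taken from \cite{GJS}. The division into large slopes, with a linear limit equation, and bounded slopes, with a Liouville theorem, is the scheme of \cite{Z}. We add two tools.
\begin{itemize}
\item An Ishii--Lions estimate that is uniform in the slope (Lemma~\ref{IL}). The usual cone is replaced by a comparison of the increments $a$ and $2a$. This is related to the use of second differences in \cite{BL} and to the coupling in \cite{LW}.
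\item A strong maximum principle for the gradient that needs no integrability of affine functions at infinity (Lemma~\ref{SMP}).
\end{itemize}

Theorem~\ref{T3} rests on a different observation. Unless $u$ is constant on $\R^n$, the far part of the operator is a strictly increasing function of the value $u(x)$. When $sp\le p-2$, this zeroth-order term dominates the near part. This agrees with the limit case $p=\infty$, where solutions are locally Lipschitz \cite{CLM}.

\subsection{Setting and notion of solution}
We write
\[
J(t)=|t|^{p-2}t,\quad K(z)=|z|^{-n-sp},\quad \Theta u(x,z)=u(x)-u(x+z),\quad \Delta_hu(x)=u(x+h)-u(x).
\]
We fix a radial $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. It splits $K$ into a near part $K^r=\chi(\cdot/r)K$ and a far part $K_r=K-K^r$. The number
\[
\sigma=sp-p+2
\]
is the order of the operator linearized at a nonconstant affine function. We often use the elementary estimate
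\begin{equation}\label{alg}
|J(b+d)-J(b)|\asymp(|b|+|d|)^{p-2}|d|,
\end{equation}
with constants depending only on $p$. The symbol $\osc$ denotes the diameter of the essential range. We write $[f]_\beta$ for the H\"older seminorm, with $[f]_0=\osc f$.

A weak solution of \eqref{eq} is a function $u\in W^{s,p}_\loc(\Omega)$ such that $\int|u|^{p-1}(1+|y|)^{-n-sp}dy<\infty$ and
\[
\frac12\iint J(\Theta u)\,\Theta\phi\,K\,dz\,dx=\int f\phi\qquad\text{for all }\phi\in C_c^\infty(\Omega).
\]
We use the following known facts about weak solutions in $B_2$. They apply in other balls by scaling and covering.

\begin{itemize}
\item[(K1)] \cite[Theorems 1.1 and 2.1]{BT} If $f$ is bounded, then $u$ is continuous. If also $sp'\ne1$, then $\|u\|_{\cC^{\min\{1,sp'\}}(B_1)}\le C(\cN(u)+\|f\|_\infty^{1/(p-1)})$.
\item[(K2)] \cite[Theorems 1.1 and 1.2]{BS} Let $f\in\cC^\beta$ with $0<\beta\le1$. If $sp+\beta>p-1$, then $\|u\|_{\cC^1(B_1)}\le C(\cN(u)+\|f\|_{\cC^\beta}^{1/(p-1)})$. If $sp\le p-2$, then $u\in\cC^\lambda_\loc$ for some $\lambda>sp'$.
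\item[(K3)] \cite[Proposition 1.5]{BT}, after \cite{KKL}. Let $u$ be continuous, and let $f\le g$ with $g$ continuous. If $\phi\in C^2$, $\nabla\phi(x)\ne0$, and $u-\phi$ attains its maximum over $B_\rho(x)$ at $x$, then
\[
{\rm PV}\int_{B_\rho}J(\Theta\phi(x,z))K\,dz+\int_{B_\rho^c}J(\Theta u(x,z))K\,dz\le g(x).
\]
The symmetric statement holds at a minimum.
\end{itemize}

Section~\ref{S2} contains the Ishii--Lions estimate. Theorem~\ref{T2} is proved in Section~\ref{S3}, and parts (i) and (ii) of Theorem~\ref{T3} in Section~\ref{S4}. All claims of optimality are proved in Section~\ref{S5}.

\section{The Ishii--Lions method near a plane}\label{S2}

In Sections~\ref{S2} and~\ref{S3} we fix $p$ and $I$ as in Theorem~\ref{T2}, so that $\sigma\in(0,2)$. Constants depend only on $n,p,I$ unless we say otherwise. Put $\br x=\max\{1,|x|\}$ and
\[
q=\min\{1,p-1\},\qquad \sigma_*=\sigma+q-1=\min\{\sigma,sp\},\qquad
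\delta_0=\min\Big\{\frac18,\ \min_{s\in I}\frac{\sigma_*}{2p}\Big\}.
\]

\begin{defi}
Let $0<\delta\le\delta_0$, $\xi\in\R^n$ and $m=1+|\xi|$. We write $u\in\cS_\delta(\xi)$ if $u\in W^{1,\infty}(\R^n)$,
\[
|\nabla u(x)-\xi|\le\br x^\delta\quad\text{a.e.},
\]
and, for some $s\in I$ and $\beta\in[0,1]$ with $\gamma=\beta+\sigma-1>0$,
\[
(-\Delta_p)^su=f\ \text{ in }B_{1/\delta},\qquad [f]_\beta\le\delta\gamma^pm^{p-2}.
\]
\end{defi}

These classes increase with $\delta$. Replacing $u$ by $\lambda r^{-1}u(r\,\cdot)$ multiplies $[f]_\beta$ by $\lambda^{p-1}r^\gamma$. Theorem~\ref{T2} will follow by iterating the next statement.

\begin{prop}\label{step}
There is $\delta\in(0,\delta_0]$ such that, for every $\xi\in\R^n$ and $u\in\cS_\delta(\xi)$, there is $\xi'$ with
\begin{equation}\label{impr}
|\xi'-\xi|\le1,\qquad\|\nabla u-\xi'\|_{L^\infty(B_1)}\le\tfrac12.
\end{equation}
\end{prop}

For any $\delta$, if $u\in\cS_\delta(\xi)$ satisfies \eqref{impr}, then $|\nabla u-\xi'|\le2|x|^\delta$ outside $B_1$. Hence
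\begin{equation}\label{resc}
|\nabla u(\rho x)-\xi'|\le\tfrac12\br x^\delta\quad\text{a.e. in }\R^n,\qquad\rho=4^{-1/\delta}.
\end{equation}

\subsection{General strategy}
In this section we show that uniform closeness of $u$ to a plane forces $\nabla u$ to be close to the slope of that plane. In Section~\ref{S3} we show that limits of $u-\xi\cdot x$ as $\delta\to0$ are affine. Together these facts give Proposition~\ref{step}.

\subsection{Basic estimates}
Suppose that $p<2$ and that $\partial_eu\ge\lambda>0$ in $B_r(y)$ for a unit vector $e$. Integrating along lines parallel to $e$, and using $p-2>-1$, we get
\begin{equation}\label{line}
\int_{B_r}|\Theta u(y,z)|^{p-2}dz\le C\lambda^{p-2}r^{n+p-2}.
\end{equation}

\begin{lem}\label{ann}
Let $u\in\cS_{\delta_0}(\xi)$, $R\ge1$, $|y|\le R$ and $0<D\le Rr$. If $|d(z)|\le D\br r^{\delta_0}$, then
\[
\int_{r/2<|z|\le r}\big|J(\Theta u(y,z)+d(z))-J(\Theta u(y,z))\big|K\,dz\le C_R\,m^{p-2}D^qr^{-\sigma_*}\br r^{\sigma_*/2}.
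\]
\end{lem}

\begin{proof}
We use \eqref{alg} and $p\delta_0\le\sigma_*/2$. If $p\ge2$, it suffices to note that $|\Theta u|+|d|\le C_Rmr\br r^{\delta_0}$.

Let $p<2$. If $|\xi|\le2(R+r)^{\delta_0}$, bound the difference by $C|d|^{p-1}$ and use $m^{2-p}\le C_R\br r^{\delta_0(2-p)}$. Otherwise $u$ has derivative at least $|\xi|/2\ge m/4$ in the direction of $\xi$ in $B_r(y)$. Bound the difference by $C|\Theta u|^{p-2}|d|$. By \eqref{line}, the integral is at most $Cm^{p-2}r^{p-2-sp}D\br r^{\delta_0}$. Finally, $r^{p-2}D\le C_RD^{p-1}$.
\end{proof}

\begin{lem}\label{IL}
For every $\eps\in(0,1)$ there is $\eta\in(0,\delta_0]$ with the following property. If $u\in\cS_\eta(\xi)$, $|\xi'-\xi|\le1$ and $\osc_{B_2}(u-\xi'\cdot x)\le\eta$, then $\|\nabla u-\xi'\|_{L^\infty(B_1)}\le\eps$.
\end{lem}

\begin{proof}
In this proof constants may depend on $\eps$, but not on $\xi$, $\gamma$ or $\eta$. Put
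\[
\mu=\min_{s\in I}\min\Big\{\frac q4,\frac{\sigma_*}2,\frac{q(2-\sigma)}4\Big\},\quad\tau=\frac\mu{2p},\quad\tau'=\frac{\tau\gamma}2,\quad
\varphi(t)=t-\frac{t^{1+\tau}+t^{1+\tau'}}{32}.
\]
Then $\tau'\le\tau\le\frac18$ and $\tau'p\le\gamma$, and $\frac78\le\varphi'\le1$ on $[0,4]$. Let $L=\eps/16$ if $|\xi'|\ge\eps/4$, and $L=\eps$ otherwise. Fix $x_0\in B_1$, and define on $\bar B_2\times\bar B_2$
\[
\phi(x,y)=\xi'\cdot(x-y)+L\varphi(|x-y|)+|x-x_0|^2,\qquad\Phi(x,y)=u(x)-u(y)-\phi(x,y).
\]
It suffices to prove $\Phi\le0$, since we may then take $x=x_0$.

Suppose that $\Phi$ has a positive maximum at $(\bar x,\bar y)$. Put $a=\bar x-\bar y\ne0$ and $t=|a|$. Then
\[
\tfrac12Lt+|\bar x-x_0|^2\le\min\{\eta,3t\}.
\]
So $t$ is as small as we wish when $\eta$ is small, and $\bar x,\bar y\in B_{3/2}$. Write
\[
X(z)=\Theta u(\bar x,z),\quad Y(z)=\Theta u(\bar y,z),\quad v(z)=u(\bar x+z)-u(\bar y+z)-\xi'\cdot a,
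\]
so that $X-Y=v(0)-v(z)$. Let $\rho=t^{1+q/4}\le t/2$. We denote by $I_1$ and $I_3$ the integrals of $(J(X)-J(Y))K$ over a set $E\subset B_\rho^c$, chosen below, and over $B_\rho^c\setminus E$. We denote by $I_2$ the difference of the principal values over $B_\rho$ for the test functions $\phi(\cdot,\bar y)$ at $\bar x$ and $-\phi(\bar x,\cdot)$ at $\bar y$.

The gradients $P$ of these test functions differ from $\xi'+L\varphi'(t)a/t$ by $O(t^{1/2})$. By the choice of $L$, they satisfy $|P|\asymp m$. We apply (K3) with $g=f$ if $\beta>0$, and with the constants $\sup f$ and $\inf f$ if $\beta=0$. This gives
\begin{equation}\label{visc}
I_1+I_2+I_3\le[f]_\beta t^\beta\le\eta\,m^{p-2}t^{1-\sigma}\gamma^pt^\gamma.
\end{equation}

\emph{Estimate of $I_1$.} Write $\xi=|\xi|e$ with $|e|=1$, and let $z\in B_t(4te)$. Since $\bar y+a=\bar x$,
\[
u(\bar x+z+a)-u(\bar y+z)-2\xi'\cdot a=v(z)+v(z+a).
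\]
Thus $\Phi(\bar x+z+a,\bar y+z)\le\Phi(\bar x,\bar y)$ gives
\[
v(z)+v(z+a)\le v(0)+L\varphi(2t)-L\varphi(t)+Ct^{3/2}.
\]
Also $v(0)\ge L\varphi(t)$. Therefore, for small $t$,
\[
(X-Y)(z)+(X-Y)(z+a)\ge L\big(2\varphi(t)-\varphi(2t)\big)-Ct^{3/2}\ge2c_1t\,\Upsilon,\qquad\Upsilon:=t^\tau+\gamma t^{\tau'}\le3.
\]
It follows that the set
\[
E=\{z:\ |z|\le6t,\ z\cdot e\ge2t,\ X-Y\ge c_1t\Upsilon\}
\]
contains $z$ or $z+a$ for every $z\in B_t(4te)$. So $|E|\ge\frac12|B_t|$.

On $E$ we have $cmt\Upsilon\le|Y|+c_1t\Upsilon\le Cmt$. Indeed, the lower bound is trivial if $|\xi|\le12$, and otherwise $|Y|\ge2t|\xi|-12t\ge t|\xi|$. By \eqref{alg}, $J(X)-J(Y)\ge cm^{p-2}t^{p-1}\Upsilon^p$ on $E$. Hence
\[
I_1\ge c\,m^{p-2}t^{1-\sigma}\big(t^{\tau p}+\gamma^pt^\gamma\big).
\]

\emph{Estimate of $I_2$.} The Hessians of the test functions are bounded by $C/t$ in the balls of radius $\rho$. The odd function $J(P\cdot z)$ has principal value zero. Moreover, $|P\cdot z|^{p-2}$ is integrable on spheres. So \eqref{alg} gives
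\[
|I_2|\le Cm^{p-2}t^{-1}\rho^{2-\sigma}\le Cm^{p-2}t^{1-\sigma+\mu}.
\]

\emph{Estimate of $I_3$.} For $|z|\le t^{1/2}$, the inequality $\Phi(\bar x+z,\bar y+z)\le\Phi(\bar x,\bar y)$ gives $X-Y\ge-Ct^{1/2}|z|$. For all $z$, the bound on $\nabla u-\xi$ gives $|X-Y|\le Ct\br z^{\delta_0}$. Thus
\[
X\ge Y-C\min\{t^{1/2}|z|,t\}\br z^{\delta_0}.
\]
We use the monotonicity of $J$, and Lemma~\ref{ann} for the radii $r=2^j\rho$, $j\geq1$. Since $q-\sigma_*=1-\sigma$,
\begin{align*}
-I_3&\le Cm^{p-2}\Big(\sum_{r\le t^{1/2}}t^{q/2}r^{1-\sigma}+\sum_{r>t^{1/2}}t^qr^{-\sigma_*}\br r^{\sigma_*/2}\Big)\\
&\le Cm^{p-2}t^{1-\sigma}|\log t|\,\big(t^{q/4}+t^{\sigma_*/2}\big).
\end{align*}

Inserting the three estimates in \eqref{visc}, we obtain
\[
c\big(t^{\mu/2}+\gamma^pt^\gamma\big)\le Ct^\mu|\log t|+\eta\gamma^pt^\gamma .
\]
This is false for small $\eta$.
\end{proof}

\section{The case $sp>p-2$}\label{S3}

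\subsection{Technical lemmas}
Let $\cG$ be the set of locally uniform limits of sequences $u_j\in\cS_{\delta_j}(0)$ with $\delta_j\to0$. Its elements are $1$-Lipschitz. The set $\cG$ is closed under locally uniform limits and under the addition of constants.

It is also invariant under $U\mapsto r^{-1}U(x_0+r\,\cdot)$. Indeed, for large $j$, the function $(1+|x_0|+r)^{-\delta_j}r^{-1}u_j(x_0+r\,\cdot)$ belongs to $\cS_{C\delta_j}(0)$, with $C=C(x_0,r)$.

We write $\Gamma_hu(x,z)=J(\Theta u(x+h,z))-J(\Theta u(x,z))$.

\begin{lem}\label{lim}
\begin{itemize}
\item[(i)] For every $U\in\cG$ there is $s\in I$ such that
\begin{equation}\label{diff}
\iint\Gamma_hU\,\Theta\phi\,K\,dz\,dx=0
\end{equation}
for all $h\in\R^n$ and all compactly supported Lipschitz functions $\phi$.
\item[(ii)] If $u_j\in\cS_{\delta_j}(\xi_j)$, $\delta_j\to0$, $|\xi_j|\to\infty$, and $u_j-\xi_j\cdot x\to w$ locally uniformly, then $w$ is affine.
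\end{itemize}
\end{lem}

The integral in \eqref{diff} converges absolutely, because $|\Gamma_hU|\le C\min\{|z|^{p-1},|h|^q|z|^{p-1-q}\}$.

\begin{proof}
In (i), let $u_j\to U$ be an approximating sequence and put $\xi_j=0$. We may assume that the exponents $s_j$ converge to some $s\in I$. Let $K_{(j)}$ be the corresponding kernels, and let $m_j=1+|\xi_j|$. Subtracting the equation from its translate gives
\[
m_j^{2-p}\iint\Gamma_hu_j\,\Theta\phi\,K_{(j)}\,dz\,dx=O(\delta_j).
\]
We have $\Gamma_hu(x+z,-z)=-\Gamma_hu(x,z)$. So the part of the integral over $|z|>R$ equals $2m_j^{2-p}\int\phi\int_{|z|>R}\Gamma_hu_jK_{(j)}$. By Lemma~\ref{ann}, this tends to $0$ as $R\to\infty$, uniformly in $j$. It remains to pass to the limit on $\{|z|\le R\}$. In case (i), the integrand is dominated by $C|z|^p\max_{s\in I}K$, and \eqref{diff} follows.

In case (ii), after rotations and passing to a subsequence, we may assume that $\xi_j=|\xi_j|e$ with $e$ fixed. Let $v=\Delta_hw$, which is bounded and Lipschitz. Then
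\[
m_j^{2-p}\Gamma_hu_j\to(p-1)|e\cdot z|^{p-2}\Theta v\qquad\text{whenever }e\cdot z\ne0.
\]
By \eqref{alg}, for bounded $x$ and $z$ these functions are dominated by $C(|e\cdot z|^{p-2}+|z|^{p-2})|z|$. Since $\sigma<2$, dominated convergence applies. We get $\int v\,\cA\phi=0$ for all $\phi\in C_c^\infty$, where
\[
\cA\phi(x)=\int\big(2\phi(x)-\phi(x+z)-\phi(x-z)\big)|e\cdot z|^{p-2}K\,dz.
\]
The function $\cA\phi$ is integrable. Its Fourier transform is $\hat\phi$ times a symbol that is positive away from the origin. By Wiener's theorem \cite[Theorem 9.3]{Ru}, $\hat v$ is supported in $\{0\}$. So $v$ is a bounded polynomial, hence a constant. As $h$ is arbitrary, $w$ is affine.
\end{proof}

Lemmas~\ref{IL} and~\ref{lim}(ii) already give Proposition~\ref{step} for large slopes:
\begin{equation}\label{large}
\text{there is $\delta_1\in(0,\delta_0]$ such that \eqref{impr} holds whenever $u\in\cS_{\delta_1}(\xi)$ and $|\xi|\ge1/\delta_1$.}
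\end{equation}
Otherwise we would have counterexamples $u_j$ as in Lemma~\ref{lim}(ii). After subtracting constants and passing to a subsequence, $u_j-\xi_j\cdot x\to\zeta\cdot x$ with $|\zeta|\le1$. Then Lemma~\ref{IL}, with $\xi'=\xi_j+\zeta$, gives \eqref{impr} for large $j$.

\begin{lem}\label{flat}
For every $\ell\in(0,1]$ there are $\eta_1,C>0$ with the following property. If $U\in\cG$, $\ell\le|e|\le1$ and $\osc_{B_2}(U-e\cdot x)\le\eta_1$, then $\osc_{B_r}\nabla U\le Cr^{\delta_1/2}$ for all $r\le1$.
\end{lem}

\begin{proof}
Let $\eps=\ell\delta_1$, take $\eta$ from Lemma~\ref{IL}, and put $\eta_1=\eta/2$. Let $u_j\to U$ be an approximating sequence. For large $j$, we have $|\nabla u_j-e|\le\eps$ in $B_1$ and $|\nabla u_j-e|\le2\br x^{\delta_1}$ in $\R^n$. So, with $\rho_0=(\eps/2)^{1/\delta_1}$,
\[
(\eps\rho_0)^{-1}u_j(\rho_0\,\cdot)\in\cS_{\delta_1}(e/\eps)\quad\text{for large }j,\qquad\text{and }|e/\eps|\ge1/\delta_1.
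\]
Apply \eqref{large}, and pass from $u$ to $2\rho^{-1}u(\rho\,\cdot)$, where $\rho=4^{-1/\delta_1}$. By \eqref{resc}, the new function satisfies the gradient condition of $\cS_{\delta_1}(2\xi')$. Moreover, $|\xi|\le|2\xi'|\le2|\xi|+2$.

This step multiplies $[f]_\beta\gamma^{-p}m^{2-p}$ by at most a fixed constant, and initially that quantity is $O(\delta_j)$. For each $k$ we can therefore repeat the step $k$ times, provided $j$ is large. Thus $\nabla u_j$ takes values in a ball of radius $2^{-k}\eps$ on $B_{\rho_0\rho^k}$. The same is then true of $\nabla U$. Since $\rho^{\delta_1/2}=\frac12$, the lemma follows.
\end{proof}

\begin{lem}[Strong maximum principle for the gradient]\label{SMP}
Let $U$ be $1$-Lipschitz on $\R^n$, satisfy \eqref{diff}, and vanish at $0$. Suppose that $|\nabla U(x)-e|\le C|x|^\alpha$ a.e.\ in $B_1$, where $|e|=1$ and $\alpha\in(0,1]$. Then $U(x)=e\cdot x$ in $\R^n$.
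\end{lem}

\begin{proof}
In this proof constants may depend on $U$. Suppose that the conclusion fails. Then the set $\{U\ne0,\ \partial_eU<1\}$ has positive measure. Indeed, otherwise $\nabla U=e$ a.e.\ in $\{U\ne0\}$. Each component of this open set would be a half-space on which $U=e\cdot x+{\rm const}$. The components containing $\pm te$ for small $t>0$ would then give $U=e\cdot x$.

Fix $r>0$ so small that $\partial_eU\ge\frac12$ in $B_{4r}$ and that the above set meets $B_r^c$ in positive measure. For small $h>0$, put
\[
W(x)=1-\frac{U(x+he)-U(x)}h.
\]
Then $W\ge0$ in $\R^n$, and $W(x)\le C(|x|+h)^\alpha$ near $0$.

\emph{Step 1: the far part is positive.} For $\lambda\in[0,1]$, define
\[
H(x,\lambda)=\frac1h\int\big[J(U(x)+\lambda h-U(y+he))-J(U(x)-U(y))\big]K_r(x-y)\,dy.
\]
Then $H(x,1-W(x))=h^{-1}\int\Gamma_{he}U(x,z)K_r(z)\,dz$. For $\lambda=1$ the integrand is nonnegative, and Fatou's lemma gives
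\[
\liminf_{(x,h)\to(0,0)}H(x,1)\ge(p-1)\int_{\{U\ne0\}}|U|^{p-2}(1-\partial_eU)K_r\,dy>0.
\]
For $\lambda=0$, a change of variables gives
\[
H(x,0)=\int J(U(x)-U(y))\,\frac{K_r(x-y+he)-K_r(x-y)}h\,dy.
\]
To justify this, insert the cut-off $\chi(y/R)$, which produces an error $O(R^{-\sigma})$. Since $\sigma>0$, we get $|H(x,0)|\le C$ for $h\le r/4$.

Next, for $b\in\R$ and $\lambda\in[\frac12,1]$,
\[
J(b+h)-J(b+\lambda h)\le C(1-\lambda)^q\big(J(b+\lambda h)-J(b)\big).
\]
This follows from \eqref{alg}, on treating $|b|\le2h$ and $|b|>2h$ separately. With $b=U(x)-U(y+he)$ it gives
\[
H(x,1)\le H(x,\lambda)+C(1-\lambda)^q\big(H(x,\lambda)+C\big).
\]
Take $\lambda=1-W(x)$. We find $c_1>0$ and $\rho\in(0,r)$ such that $H(x,1-W(x))\ge c_1$ for all $x\in B_\rho$ and all small $h$.

\emph{Step 2: the near part cannot compensate.} Let $k(x,y)$ be $K^r(x-y)$ times the difference quotient of $J$ between $U(x+he)-U(y+he)$ and $U(x)-U(y)$. Set $k=0$ where these two numbers agree. The kernel $k$ is symmetric and nonnegative. By \eqref{diff} and Step 1,
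\begin{equation}\label{super}
c_1\int\phi\le\frac12\iint k(x,y)\,(W(x)-W(y))(\phi(x)-\phi(y))\,dy\,dx
\end{equation}
for every Lipschitz $\phi\ge0$ that vanishes outside $B_\rho$. Moreover,
\[
\int k(x,y)|x-y|^2dy\le C\qquad\text{for }x\in B_\rho,
\]
uniformly in $h$. For $p\ge2$ this follows from $k\le C|x-y|^{p-2}K^r$. For $p<2$ it follows from $k\le C|U(x)-U(y)|^{p-2}K^r$ and \eqref{line}.

Fix $Q>1+n/\alpha$. Let $Z=\big(\eps(1-|x|/\rho)_+-W\big)_+$ and take $\phi=Z^Q$. If $D=Z(x)-Z(y)>0$, then $W(x)-W(y)\le\eps|x-y|/\rho-D$. Therefore
\[
(W(x)-W(y))(\phi(x)-\phi(y))\le QZ(x)^{Q-1}D\,\big(\eps|x-y|/\rho-D\big)_+\le C\eps^2|x-y|^2Z(x)^{Q-1}.
\]
So \eqref{super} gives $\int Z^Q\le C\eps^2\int Z^{Q-1}$. By H\"older's inequality, $\|Z\|_{L^Q}\le C\eps^2$.

Now choose $h=c\,\eps^{1/\alpha}$ with $c$ small. Then $Z\ge\eps/4$ on $B_h$ for small $\eps$. Hence $\eps^{1+n/(\alpha Q)}\le C\eps^2$, which fails as $\eps\to0$.
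\end{proof}

\begin{lem}\label{Liou}
Every $U\in\cG$ is affine.
\end{lem}

\begin{proof}
We may assume that $L=\|\nabla U\|_\infty>0$. Take $\eta_1$ from Lemma~\ref{flat} with $\ell=L/2$. Choose points of differentiability $x_i$ such that $e_i=\nabla U(x_i)$ satisfies $|e_i|\ge\ell$ and $e_i\to e$, with $|e|=L$. The function
\[
\Xi_i(r)=r^{-1}\osc_{B_{2r}(x_i)}(U-e_i\cdot x)
\]
is continuous and tends to $0$ as $r\to0$.

Suppose first that, for some $i$, $\Xi_i(r)\le\eta_1$ for all $r$. Lemma~\ref{flat} gives $\osc_{B_R(x_i)}\nabla U\le C(R/r)^{\delta_1/2}$ for all $r\ge R$. So $U$ is affine.

Otherwise, choose $r_i$ with $\Xi_i(r_i)=\eta_1$. Put $U_i=r_i^{-1}(U(x_i+r_i\,\cdot)-U(x_i))\in\cG$. The vector $e_i=\nabla U_i(0)$ is the limit of the averages of $\nabla U_i$ over small balls centred at $0$. So Lemma~\ref{flat} gives $|\nabla U_i-e_i|\le C|x|^{\delta_1/2}$ a.e.\ in $B_1$.

A subsequence converges to an $L$-Lipschitz function $V\in\cG$ such that
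\[
V(0)=0,\qquad|\nabla V-e|\le C|x|^{\delta_1/2}\ \text{ in }B_1,\qquad\osc_{B_2}(V-e\cdot x)=\eta_1>0.
\]
By Lemma~\ref{lim}(i), Lemma~\ref{SMP} applies to $V/L$. It gives $V=e\cdot x$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{T2}}

\begin{proof}[Proof of Proposition~\ref{step}]
Suppose that $u_j\in\cS_{\delta_j}(\xi_j)$ are counterexamples, with $\delta_j\to0$ and $u_j(0)=0$. By \eqref{large}, $|\xi_j|\le M:=1/\delta_1$ for large $j$. Then $u_j/(1+M)\in\cS_{\delta_j}(0)$. By Lemma~\ref{Liou}, a subsequence of $u_j-\xi_j\cdot x$ converges locally uniformly to a linear function $\zeta\cdot x$, and $|\zeta|\le1$. Lemma~\ref{IL}, with $\xi'=\xi_j+\zeta$, gives \eqref{impr} for large $j$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Take $\delta$ from Proposition~\ref{step}, and put $\rho=4^{-1/\delta}$ and $\alpha_0=\delta/2$. Since $\alpha_0\le\sigma_*/p$, replacing $\beta$ by $\min\{\beta,q\}$ does not change $\alpha$. So we assume that $\beta\le q$. We also normalize $\cN(u)+\|f\|_{\cC^\beta}^{1/(p-1)}\le1$. Constants may now depend on $s$ and $\beta$.

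By (K1) or (K2), $\|u\|_{\cC^1(B_{7/4})}\le C$. Let $\tilde u$ be the product of $u$ with a cut-off that is supported in $B_{7/4}$ and equals $1$ on $B_{3/2}$. In $B_{5/4}$, the function $\tilde u$ solves \eqref{eq} with right-hand side
\[
f(x)+\int_{|y|>3/2}\big[J(u(x)-\tilde u(y))-J(u(x)-u(y))\big]K(x-y)\,dy.
\]
This is bounded in $\cC^\beta$, because $\beta\le q$.

Fix $x_0\in B_1$. Choose $M$ large and then $r$ small, independently of $x_0$, so that $v=(Mr)^{-1}\tilde u(x_0+r\,\cdot)$ has the following properties. It is $1$-Lipschitz on $\R^n$, and it solves \eqref{eq} in $B_{1/\delta}$ with a right-hand side whose seminorm is at most $\delta\gamma^p/3$.

We claim that $v_k=\rho^{-k(1+\alpha)}v(\rho^k\,\cdot)$ belongs to $\cS_\delta(\xi_k)$ for suitable vectors $\xi_k$. This holds for $k=0$ with $\xi_0=0$. Suppose that it holds for $k-1$. Proposition~\ref{step}, \eqref{resc} and $\rho^{-\alpha}\le2$ give the gradient condition for $v_k$, with $\xi_k=\rho^{-\alpha}\xi_{k-1}'$.

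The right-hand side for $v_k$ has seminorm at most $\frac13\delta\gamma^p\rho^{k(\gamma-\alpha(p-1))}$. For $p\ge2$ this suffices, as $\alpha(p-1)\le\gamma$. For $p<2$, note that $1+|\xi_k|\le3\rho^{-k\alpha}$, because $|\nabla v_k|\le\rho^{-k\alpha}$. Thus $(1+|\xi_k|)^{p-2}\ge\frac13\rho^{k\alpha(2-p)}$, and the required bound follows from $\alpha\le\gamma$. This proves the claim.

Hence $\osc_{B_{\rho^k}}\nabla v\le2\rho^{k\alpha}$ for all $k$. Since $x_0$ is arbitrary, $\|u\|_{C^{1,\alpha}(B_1)}\le C$.
\end{proof}

\section{The case $sp\le p-2$}\label{S4}

Now $p>2$ and $\sigma\le0$, and $\beta$ is as in Theorem~\ref{T3}. Let $u$ solve \eqref{eq} in $B_8$, with $f\in\cC^\beta(B_8)$. Put $w(y)=(1+|y|)^{-n-sp}$ and
\[
F_r(x,t)=\int J(t-u(y))K_r(x-y)\,dy-f(x),\qquad0<r\le1.
\]
By (K2), the near part of the operator converges absolutely and is continuous. So the equation holds pointwise:
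\begin{equation}\label{E}
\int J(\Theta u(x,z))K^r(z)\,dz+F_r(x,u(x))=0\qquad\text{for }x\in B_6.
\end{equation}
We prove the following quantitative form of Theorem~\ref{T3}(i).

\begin{prop}\label{quant}
Suppose that, for some $\Lambda\ge1$,
\begin{gather}
\sup_{B_8}|u|+\int|u|^{p-2}w+\|F_1(\cdot,0)\|_{\cC^\beta(B_6)}\le\Lambda,\label{H1}\\
\inf_{t\in\R}\int|t-u|^{p-2}w\ge\Lambda^{-1}.\label{H2}
\end{gather}
Then $\|u\|_{\cC^\beta(B_1)}\le C(n,s,p,\beta,\Lambda)$.
\end{prop}

We first record some consequences of the hypotheses. Write
\[
F_r(x,t)=F_1(x,0)+\int[J(t-u)-J(-u)]K_1(x-y)\,dy+\int J(t-u)(K_r-K_1)(x-y)\,dy.
\]
For $|t|\le\Lambda$, the $\cC^\beta$ norm in $t$ of the bracket is at most $C(1+|u(y)|)^{p-2}$. The last integral involves only $y\in B_7$. So \eqref{H1} gives, for some $N=N(n,s,p,\beta)$,
\begin{equation}\label{Fr}
\|F_r\|_{\cC^\beta(B_6\times[-\Lambda,\Lambda])}\le Cr^{-N}.
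\end{equation}
By \eqref{E} with $r=1$, the function $u\mathbf 1_{B_8}$ solves an equation in $B_6$ whose right-hand side is bounded by $C$. So \eqref{H1} and (K1) give
\begin{equation}\label{apriori}
\|u\|_{\cC^{sp'}(B_5)}\le C.
\end{equation}
Finally, $\partial_tF_r(x,t)\ge c\int_{|y-x|\ge r}|t-u|^{p-2}w\,dy$. Hence \eqref{H2} provides $c_0,r_0>0$ such that
\begin{equation}\label{mono}
\partial_tF_r\ge c_0\quad\text{on }B_6\times[-\Lambda,\Lambda],\qquad\text{for all }r\le r_0.
\end{equation}

\subsection{Technical lemmas}

\begin{lem}\label{MP}
Let $0<R'<R\le5$, $\eps\in(0,1]$ and $V\in C(\bar B_R)$. Suppose that, for every $r\le r_0$ and $|x|\le R-r$,
\[
\int_{B_r}k_r(x,z)\Theta V(x,z)\,dz+A_r(x)V(x)=G_r(x),
\]
where $k_r\ge0$, $\int_{B_r}k_r|z|\,dz\le C_0r^\eps$, $A_r\ge c_0$ and $|G_r|\le Mr^{-N}$. Then $\sup_{B_{R'}}|V|\le CM$, with $C$ independent of $V$ and $M$.
\end{lem}

\begin{proof}
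Let $S(\rho)=\sup_{B_\rho}|V|$, and let $R'\le\rho<\rho+d\le R$. Maximize
\[
V-2S(\rho+d)\,d^{-1}(|x|-\rho)_+
\]
over $\bar B_{\rho+d}$. A positive maximum is attained at some $\bar x$ with $|\bar x|\le\rho+d/2$. There $\Theta V(\bar x,z)\ge-2S(\rho+d)|z|/d$ for $|z|\le d/2$. So, for $r\le\min\{r_0,d/2\}$,
\[
c_0\sup_{B_\rho}V\le Mr^{-N}+2C_0r^\eps d^{-1}S(\rho+d).
\]
The same holds for $-V$. Choosing $r=cd^{1/\eps}$ with $c$ small gives $S(\rho)\le\frac12S(\rho+d)+CMd^{-N/\eps}$. The standard iteration lemma \cite[Lemma 6.1]{Gi} completes the proof.
\end{proof}

The next lemma is a H\"older estimate for a linear equation of order at most zero. When $sp=p-2$, its kernel may have infinite mass at some points and finite mass at others.

\begin{lem}\label{Hol}
Let $0<\alpha<\theta\le\min\{1,p-2\}$ and $r_0\le1$. Let $u_0,u_1$ be $\Lambda$-Lipschitz on $B_{2r_0}$, let $u_\tau=(1-\tau)u_0+\tau u_1$, and put
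\[
d(x,y)=\int_0^1J'(u_\tau(x)-u_\tau(y))\,d\tau,\qquad\kappa(x,y)=d(x,y)K^{r_0}(x-y).
\]
Suppose that $V$ is Lipschitz on $B_{2r_0}$ and that
\[
\int\kappa(x,y)(V(x)-V(y))\,dy+A(x)V(x)=G(x)\quad\text{in }B_{r_0}.
\]
Suppose also that $A\ge\Lambda^{-1}$ and $\|V\|_\infty+\|A\|_{\cC^\theta}+\|G\|_{\cC^\theta}\le\Lambda$. Then $\omega(r):=\osc_{B_r}V\le Cr^\alpha$, where $C=C(n,s,p,\alpha,\theta,r_0,\Lambda)$.
\end{lem}

\begin{proof}
With $\ell=\max\{|x-y|,|x'-y'|\}$, we have
\begin{equation}\label{d}
\begin{gathered}
d(x,y)\le C\min\{|x-y|^{p-2},\,d(0,x)+d(0,y)\},\\
|d(x,y)-d(x',y')|\le C\ell^{p-2-\theta}(|x-x'|+|y-y'|)^\theta.
\end{gathered}
\end{equation}
Since $sp\le p-2$, it follows that $|\kappa(x,y)-\kappa(0,y)|\le C|x|^\theta|y|^{-n-\theta}$ for $|y|\ge2|x|$.

Let $r_j=2^{1-j}r_0$ and $M_j=\max\{1,\max_{i\le j}r_i^{-\alpha}\omega(r_i)\}$. Always $M_{j+1}\le2M_j$. We show that $M_{j+1}=M_j$ for all but a bounded number of $j$, which proves the lemma.

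Let $R\ge2$ be a constant to be fixed, and let $r=r_j$ satisfy $Rr\le r_0/4$. Put
\[
\cA_j=A(0)+\int_{|y|\ge Rr}\kappa(0,y)\,dy,\qquad b=G(0)+\int_{|y|\ge Rr}\kappa(0,y)V(y)\,dy.
\]
For $|x|\le r$, the equation becomes
\[
\int_{B_{Rr}}\kappa(x,y)(V(x)-V(y))\,dy+\cA_jV(x)=b+\mathcal E(x),
\]
where
\[
|\mathcal E|\le Cr^\theta\Big(1+\int_{Rr}^{2r_0}\frac{\omega(t)}{t^{1+\theta}}\,dt\Big)\le CR^{\alpha-\theta}M_jr^\alpha.
\]
The maximum of $V-4\omega(Rr)r^{-1}(|x|-r/2)_+$ over $\bar B_{Rr}$ is attained in $\bar B_r$. Evaluate the equation there, do the same for $-V$, and add. This gives
\[
\omega(r/2)\le C\cA_j^{-1}\big(R^{\alpha-\theta}+R^\alpha\eta_j\big)M_jr^\alpha,\qquad
\eta_j=\frac1r\sup_{|x|\le r}\int_{B_{Rr}}\kappa(x,y)|x-y|\,dy.
\]
Fix $R$ so that $C\Lambda R^{\alpha-\theta}\le\frac14$. Then there is $c>0$ such that $M_{j+1}=M_j$ unless $\eta_j>c\cA_j$. In the latter case we call $j$ bad.

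Let $\lambda_j=(Rr)^{2-p}\sup_{B_{Rr}}d(0,\cdot)$. By \eqref{d},
\[
\eta_j\le C(Rr)^{-\sigma}\int_0^2\min\{t^{p-2},\lambda_j\}\,t^{-sp}\,dt\le C.
\]
The integral tends to $0$ with $\lambda_j$. So every bad $j$ satisfies
\[
\cA_j\le C,\qquad(Rr_j)^{-\sigma}\ge c,\qquad\lambda_j\ge c.
\]
The last two inequalities and \eqref{d} show that $\kappa(0,\cdot)\ge cr_j^{-n}$ on a ball of radius $cr_j$ inside the annulus $\{cr_j<|y|<2Rr_j\}$. These annuli have bounded overlap. Suppose that $j$ is bad and that there are $l$ bad indices up to $j$. All but a bounded number of their annuli lie outside $B_{Rr_j}$. Hence $c(l-C)\le\cA_j\le C$, and $l$ is bounded.
\end{proof}

\subsection{Proof of Theorem~\ref{T3}(i) and (ii)}

\begin{proof}[Proof of Proposition~\ref{quant}]
\emph{Step 1: exponents up to $1$.} Let $V=\Delta_hu$ with $|h|\le\frac12$. Subtracting \eqref{E} at $x$ from \eqref{E} at $x+h$ gives the equation of Lemma~\ref{MP} in $B_4$, with
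\[
k_r=K^r\int_0^1J'(\Theta u+\tau\Theta V)\,d\tau,\qquad A_r=\int_0^1\partial_tF_r(x,u+\tau V)\,d\tau,
\]
and $G_r=F_r(x,u(x+h))-F_r(x+h,u(x+h))$. By \eqref{apriori},
\[
\int k_r|z|\,dz\le Cr^{1+sp'(p-2)-sp}=Cr^{1-sp'},
\]
and $sp'<1$. By \eqref{Fr} and \eqref{mono}, $|G_r|\le Cr^{-N}|h|^{\min\{\beta,1\}}$ and $A_r\ge c_0$. Lemma~\ref{MP} gives $\|u\|_{\cC^{\min\{\beta,1\}}(B_3)}\le C$.

It remains to prove the following induction step. Let $1\le k<\beta$ be an integer, and put $\theta=\min\{1,\beta-k\}$. If $u$ is bounded in $\cC^k$ on a ball, then it is bounded in $\cC^{k+\theta}$ on each smaller ball. Note that $\theta\le\min\{1,p-2\}$. Below we shrink the ball, and $r_0$, as needed.

\emph{Step 2: remainder terms.} Suppose that $u$ is bounded in $\cC^{k+\alpha}$, with $0\le\alpha<1$. Let $0<\vartheta\le\theta$, $|\mu|\le k-1$ and $1\le j\le k$. Then $|\Delta_h\Theta\partial^\mu u|\le C\min\{|z|,|h||z|^\alpha\}$. With $\epsilon=(|h||z|^{\alpha-1})^\vartheta$, this gives
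\begin{equation}\label{fac}
\begin{aligned}
|\Theta\partial^\mu u|&\le C|z|,&\qquad|\Delta_h\Theta\partial^\mu u|&\le C|z|\epsilon,\\
|J^{(j)}(\Theta u)|&\le C|z|^{p-1-j},&|\Delta_hJ^{(j)}(\Theta u)|&\le C|z|^{p-1-j}\epsilon.
\end{aligned}
\end{equation}
Here we used that either $j+\vartheta\le p-1$ or $J$ is a polynomial.

By a \emph{remainder} we mean a product
\[
P=J^{(j)}(\Theta u)\prod_{i=1}^j\Theta\partial^{\mu_i}u,\qquad2\le j\le k,\quad1\le|\mu_i|\le k-1,
\]
whose factors may be evaluated at different translates of $x$. By \eqref{fac},
\begin{equation}\label{remb}
\|P(\cdot,z)\|_{\cC^\vartheta}\le C|z|^{p-1-\vartheta(1-\alpha)}.
\end{equation}
Since $p-1-sp\ge1$, the integral $\int PK^r\,dz$ is bounded in $\cC^\vartheta$ whenever $\vartheta(1-\alpha)<1$.

\emph{Step 3: $u\in\cC^{k+\alpha}$ for every $\alpha<\theta$.} Let $|\nu|=k-1$, let $e$ be a coordinate vector, and put $V=h^{-1}\Delta_{he}\partial^\nu u$. This function is Lipschitz, and it is bounded uniformly in $h$. Apply $h^{-1}\Delta_{he}\partial^\nu$ to \eqref{E} with $r=r_0$.

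For $k=1$ we get the equation of Step 1, divided by $h$. It has the form required in Lemma~\ref{Hol}, with $u_0=u$ and $u_1=u(\cdot+he)$. By \eqref{Fr}, $A$ and $G$ are bounded in $\cC^\theta$.

For $k\ge2$, use the chain rule and the Leibniz rule for differences, and write each difference quotient other than $V$ as an average of derivatives. The integrand becomes $J'(\Theta u)\Theta V$ plus a sum of averages of remainders. The term $F_{r_0}(x,u(x))$ becomes $\partial_tF_{r_0}(x,u)V$ plus a function that is bounded in $\cC^\theta$. By Step 2 with $\alpha=0$, we get the equation of Lemma~\ref{Hol} with $u_0=u_1=u$, and with $A$ and $G$ bounded in $\cC^\vartheta$ for every $\vartheta<\theta$.

In both cases, Lemma~\ref{Hol} applies around every point. It bounds $V$ in $\cC^\alpha$ uniformly in $h$, for each $\alpha<\theta$.

\emph{Step 4: the endpoint.} Fix $\alpha<\theta$ with $\alpha>\theta(1-\alpha)$. Let $W=\partial^\mu u$ with $|\mu|=k$. By Step 3, we may differentiate \eqref{E} $k$ times under the integral sign. By Step 2 with $\vartheta=\theta$, and by \eqref{Fr},
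\[
\int J'(\Theta u)\,\Theta W\,K^r\,dz+\partial_tF_r(x,u)\,W=G_r,\qquad\|G_r\|_{\cC^\theta}\le Cr^{-N}.
\]
By \eqref{fac},
\begin{equation}\label{comm}
|\Delta_hJ'(\Theta u)|\,|\Theta W|\le C|h|^\theta|z|^{p-2+\alpha-\theta(1-\alpha)},
\end{equation}
and this is integrable against $K^r$. Hence $V=\Delta_hW$ satisfies the hypotheses of Lemma~\ref{MP}, with $k_r=J'(\Theta u)K^r$, $\eps=1$ and $M=C|h|^\theta$. So $W$ is bounded in $\cC^\theta$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}(i)]
We may assume that $u$ is not constant on $\R^n$. Then $t\mapsto\int|t-u|^{p-2}w$ is continuous and positive, and it tends to infinity with $|t|$. Also, $F_1(\cdot,0)+f$ is smooth. So, after translation and scaling, \eqref{H1} and \eqref{H2} hold near any point of $\Omega$ for some $\Lambda$.
\end{proof}

The constant $\Lambda$ is not controlled by $\cN(u)$ at the original scale. To prove (ii), we select a scale at which it is universal.

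\begin{proof}[Proof of Theorem~\ref{T3}(ii)]
Normalize $\cN(u)\le1$. Fix $x_0\in B_1$, and put $v=u(x_0+\cdot)-u(x_0)$. We may assume that $v\not\equiv0$. Fix an integer $l>\beta+1$, and define
\[
Q(\rho)=\sup_{B_\rho}|v|+\Big(\int|v(\rho y)|^{p-2}w(y)\,dy\Big)^{\frac1{p-2}},\qquad0<\rho\le1.
\]
This function is continuous. It satisfies $Q(\rho)<C_0\rho^l$ on $[\frac18,1]$ for a universal $C_0$. It also satisfies $Q(\rho)\ge c_v\rho^{sp/(p-2)}\ge c_v\rho$ for some $c_v>0$. So there is a largest $\rho\in(0,\frac18)$ with $Q(\rho)=C_0\rho^l$.

The function $U=v(\rho\,\cdot)/(C_0\rho^l)$ solves the homogeneous equation in $B_8$, and
\begin{equation}\label{U}
U(0)=0,\qquad|U(y)|\le\br y^l\ \text{ in }B_{1/\rho},\qquad\sup_{B_1}|U|+\Big(\int|U|^{p-2}w\Big)^{\frac1{p-2}}=1.
\end{equation}
We verify \eqref{H1} and \eqref{H2} for $U$, with a universal $\Lambda$.

Let $g(x)=F_1(x,0)=-\int J(U(y))K_1(x-y)\,dy$, and fix an integer $j>l(p-1)$. By \eqref{U} and the tail bound for $v$, on $B_6$ we have
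\[
|D^jg|\le C\int|U|^{p-1}(1+|y|)^{-n-sp-j}\,dy\le C+C\rho^{sp+j-l(p-1)}\le C.
\]
So $g$ differs from a polynomial $P$ of degree less than $j$ by a function that is bounded in $C^j(B_6)$.

Let $x_1\in B_5$ and $\eps\in(0,1)$. The maximum of $U-3\cdot8^l\eps^{-1}|x-x_1|$ over $\bar B_7$ is attained at some $\bar x\in B_\eps(x_1)$. There $\Theta U(\bar x,z)\ge-C_\eps|z|$ for $|z|\le1$. Since $sp<p-1$, equation \eqref{E} gives $F_1(\bar x,U(\bar x))\le C_\eps$. By \eqref{U}, $|F_1(\bar x,U(\bar x))-g(\bar x)|\le C$, so $P(\bar x)\le C_\eps$. The same argument applies to $-U$. Therefore
\[
\sup_{B_5}|P|\le C_\eps+\eps\sup_{B_6}|\nabla P|\le C_\eps+C\eps\sup_{B_5}|P|,
\]
by the equivalence of norms on polynomials of bounded degree. Taking $\eps$ small bounds $P$. This proves \eqref{H1}, and hence \eqref{apriori}.

We turn to \eqref{H2}. If $\sup_{B_1}|U|\ge\frac12$, it follows from $U(0)=0$ and \eqref{apriori}. Otherwise $\int|U|^{p-2}w\ge2^{2-p}$. This gives \eqref{H2} for $|t|\le c$, while $U(0)=0$ and \eqref{apriori} give it for $|t|>c$.

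By Proposition~\ref{quant}, $\|U\|_{\cC^\beta(B_1)}\le C$. Let $T$ be the Taylor polynomial of $v$ at $0$, of the largest degree below $\beta$. Its coefficients of degree $i$ are bounded by $C\rho^{l-i}$, and $|v-T|\le C\rho^{l-\beta}|x|^\beta$ in $B_\rho$. For $\rho\le|x|<1$, we have $|v|+|T|\le C|x|^l$. So $|v-T|\le C|x|^\beta$ in $B_1$. This holds for every $x_0\in B_1$. Campanato's characterization of H\"older spaces gives $\|u\|_{\cC^\beta(B_1)}\le C$.
\end{proof}

\section{Optimality}\label{S5}

\begin{proof}[Proof of Theorem~\ref{T3}(iii)]
Choose $g:\R^n\to[-1,1]$ as follows. It is Lipschitz in $B_2$, equals $1$ near $e_1$, and equals $-1$ near $-e_1$. Outside $B_2$, it takes every rational value in $[-1,1]$ on a set of positive measure. Let $u$ minimize
\[
\iint_{\R^{2n}\setminus(B_1^c\times B_1^c)}|u(x)-u(y)|^pK(x-y)\,dx\,dy
\]
subject to $u=g$ outside $B_1$. Then $|u|\le1$ and $(-\Delta_p)^su=0$ in $B_1$. By part (i), $u\in\cC^{p-1}_\loc(B_1)$.

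The function $u$ is not constant in $B_1$. Indeed, if $u\equiv c$ there, then $\int_{B_1^c}J(c-g(y))K(x-y)\,dy$ would vanish for all $x\in B_1$. But this integral blows up as $x\to e_1$ if $c\ne1$, and as $x\to-e_1$ if $c=1$. So there is $x_0\in B_1$ with $\nabla u(x_0)\ne0$ and $u(x_0)$ rational. The set $\{u=u(x_0)\}\setminus B_2$ has positive measure.

Suppose that $u\in\cC^\lambda(B_{2r}(x_0))$, with $p-1<\lambda<p$. We take $r$ so small that this ball lies in $B_1$ and $\nabla u\ne0$ in it. Write $p-1=k+\theta$, with $k$ an integer and $0<\theta\le1$. For a function $\psi$ of one variable, define
\[
T\psi=\lim_{h\downarrow0}\frac{\psi^{(k)}(h)-\psi^{(k)}(0)}{h^\theta}\ \text{ if }\theta<1,\qquad
T\psi=\lim_{h\downarrow0}\frac{\psi^{(k)}(h)+\psi^{(k)}(-h)-2\psi^{(k)}(0)}h\ \text{ if }\theta=1.
\]
Then $T$ vanishes on $\cC^\lambda$. Now let $\zeta$ be smooth, and let $b\in\cC^\lambda$ satisfy $b(0)=0$ and $b'(0)>0$. Then
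\[
T[\zeta J(b)]=c_p\,\zeta(0)\,b'(0)^{p-1},\qquad c_p>0.
\]
Indeed, in the $k$-th derivative, every term other than $\zeta J^{(k)}(b)(b')^k$ is $O(|h|^{1+\theta})$. Moreover, $J^{(k)}(t)$ is a positive multiple of $t^\theta$ for $t>0$. If $\theta=1$, then $p$ is odd, and $J^{(k)}(t)$ is a positive multiple of $|t|$.

Apply $T$ to \eqref{E} along the line $x=x_0+he$, where $e=\nabla u(x_0)/|\nabla u(x_0)|$. We may pass $T$ under both integrals, by dominated convergence. For the far integrand, the $\cC^{p-1}$ norm in $h$ is at most $Cw(y)$. For the near integrand, the $\cC^\theta$ seminorm of the $k$-th derivative of $J(\Theta u)$ is at most $C|z|^{p-2+\eps}$ for some $\eps>0$. This follows from \eqref{remb}, from \eqref{comm}, and from $|\Delta_h\Theta D^ku|\le C|h|^\theta|z|^\eps$.

Since $\Theta u(x_0,z)\ne0$ for a.e.\ $z\in B_r$, the near integral contributes zero. In the far integral, only the points $y$ with $u(y)=u(x_0)$ contribute. Thus
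\[
0=c_p|\nabla u(x_0)|^{p-1}\int_{\{u=u(x_0)\}}K_r(x_0-y)\,dy>0,
\]
a contradiction.
\end{proof}

\begin{rem}[The threshold \eqref{thr}]
Let $sp\le p-1$ and $\beta_0=\min\{1,p-1-sp\}$. For any $\eps\in(0,1)$, every $u\in C_c^{1,\eps}(\R^n)$ solves \eqref{eq} with $f\in\cC^{\beta_0}$.

For $sp<p-1$, this follows from \eqref{alg} and the bounds
\[
|\Theta u|\le C\min\{|z|,1\},\qquad|\Delta_h\Theta u|\le C\min\{|z|,|h|,|h||z|^\eps\}.
\]
For $sp=p-1$, it follows from $|J(\Theta u)+J(\nabla u(x)\cdot z)|\le C|z|^{p-1+\eps q}$ for $|z|\le1$. As $\eps$ is arbitrary, no exponent $\alpha>0$ works in Theorem~\ref{T1} when $\beta=\beta_0$. For $p\geq2$, compare \cite[Remark 1.3]{GJ}.

Similarly, let $\frac{sp}{p-2}<\beta\le1$. Then every compactly supported $u\in\cC^\beta$ has $(-\Delta_p)^su\in\cC^\beta$. So for these $\beta$ nothing can be gained in Theorem~\ref{T3}(i). For $\beta<\frac{sp}{p-2}$, the exponent $\frac{sp+\beta}{p-1}$ of \cite{BS} is larger than $\beta$.
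\end{rem}

\begin{rem}[The exponents in Corollary~\ref{cor}]
Let $sp>p-1$. For $p\ge2$ and $\lambda$ slightly larger than $sp'$, the function $\min\{|x|^\lambda,1\}$ has a bounded right-hand side near $0$; see \cite{BLS} and \cite[Remark 1.3]{GJ}.

For $p<2$, let $\sigma<\lambda<2$, and let $u\in\cC^\lambda$ be compactly supported and equal to $x_1+|x|^\lambda$ near $0$. Since $\nabla u\ne0$ near $0$, estimate \eqref{alg} gives there
\[
|J(\Theta u)+J(\nabla u(x)\cdot z)|\le C|\nabla u(x)\cdot z|^{p-2}|z|^\lambda .
\]
This is integrable against $K$ on $B_1$. So $(-\Delta_p)^su$ is bounded near $0$, while $u$ is no better than $\cC^\lambda$. Hence the exponent $\sigma=sp-p+2$ cannot be increased. In this range $\sigma<sp'$, so solutions with bounded $f$ need not belong to $\cC^{sp'}_\loc$ when $p<2$.
\end{rem}

\end{document}
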